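# Uniqueness of tangent cones for Hermitian Yang–Mills connections and pseudo-holomorphic maps on almost complex manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hermitian Yang–Mills equations make sense on any almost Hermitian manifold, and their solutions can have singularities. This article proves that a singular solution has at most one tangent cone at each point, and that its rescaled energy measures converge. The almost complex structure need not be integrable, the singularities need not be isolated, and bubbling is allowed. The proof bounds the total length of the path of rescaled connections in terms of the energy. The same method proves that tangent maps are unique for locally approximable pseudo-holomorphic maps into any closed symplectic manifold with a tame almost complex structure. These results answer two questions of Caniato and Rivière.

## 1 Introduction

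This article studies the small scale structure of Hermitian Yang–Mills connections when holomorphic coordinates are not available. Let $(M,J,g)$ be an almost Hermitian manifold of real dimension $2n\ge 6$. It is enough for $J$ and $g$ to be Hölder continuous. A unitary connection $A$ with curvature $F$ is Hermitian Yang–Mills when
$$F^{0,2}=0\quad\text{and}\quad i\Lambda F=\text{constant}\cdot\mathrm{Id},\tag{1.1}$$
where $\Lambda$ is contraction with the Hermitian form. The energy of such a connection is governed by the 4–form
$$q(F)=\frac1{4\pi^2}\operatorname{tr}(F\wedge F).\tag{1.2}$$
This form represents $2c_2-c_1^2$, so its periods are integers.

**Definition 1.1** An *instanton* is a smooth unitary connection on a rank $k$ Hermitian bundle over $M-S$ with the following properties:

- $S$ is closed, with locally finite $(2n-4)$–dimensional Hausdorff measure.
- $|F|$ is locally square integrable on $M$.
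- $F^{0,2}=0$, and $\Lambda F$ is locally bounded on $M$.
- $q(F)$ is closed as a current on $M$.

The first two points are the usual admissibility conditions, and the third includes (1.1). The fourth is the stationarity condition which gives the monotonicity formula. It is automatic when $\mathcal H^{2n-5}(S)=0$, because almost every coordinate 5–plane then misses $S$.

An *Uhlenbeck limit* will mean a pair $(A,\mu)$ obtained from a sequence of smooth instantons with locally uniform bounds on the energy and on $\Lambda F$. The sequence converges smoothly to $A$, up to gauge, off a set $S$ as in the first point above. Its energy measures converge to $\mu$. The fourth point is not required of the limit.

Fix a point of $M$, and coordinates centered there in which $J$ and $g$ are standard at the origin. Let $\delta_r$ denote multiplication by $r$ on $\mathbb C^n$.

**Definition 1.2** A *tangent cone* of $A$ is a connection $A_\infty$ over $\mathbb C^n-Z$, with $Z$ closed and of locally finite $\mathcal H^{2n-4}$ measure, which arises as follows. For some sequence $r_i\to0$, the connections $\delta_{r_i}^*A$ are eventually defined near each compact subset of $\mathbb C^n-Z$, and they converge there smoothly, up to gauge, to $A_\infty$.

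The compactness theory which produces tangent cones can be found in [Ti], [TT] and [CW]. The issue is whether the cone depends on the sequence, and the answer in brief is this:

*At each point, the tangent cone of an instanton and the energy that bubbles off on the way to it are independent of the sequence of scales.*

### 1.a Examples

Let $\mathbb S\subset\mathbb C^n$ be the unit sphere and $\pi:\mathbb S\to\mathbb P=\mathbb{CP}^{n-1}$ the Hopf map. Let $\xi$ generate the circle action, with period $2\pi$. Let $\vartheta$ be the standard contact form, scaled so that $\vartheta(\xi)=1/2\pi$. Then $d\vartheta$ is the pull-back of the Fubini–Study form which gives a line area 1, and $\mathrm{vol}=\vartheta\wedge d\vartheta^{n-1}$ has total mass 1.

**Example 1.3** Let $A_0$ be a Hermitian–Einstein connection on a bundle of rank $k$ and slope $y$ over $\mathbb P$. Then $\pi^*A_0+2\pi iy\,\vartheta$ defines a dilation invariant instanton on $\mathbb C^n$. Its holonomy around a Hopf circle is $e^{-2\pi iy}$, which is a root of unity. These cones come in continuous families, because stable bundles do.

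**Example 1.4** On a Kähler manifold, Bando and Siu [BS] show that an admissible solution of (1.1) defines a reflexive sheaf, and is smooth off a subvariety of complex codimension three. It is thus an instanton in the sense above.

**Example 1.5** The link of a conical $G_2$–instanton on $\mathbb R^7$ solves (1.1) on the nearly Kähler $S^6$. Here $J$ is not integrable, and all local holomorphic functions are constant.

### 1.b The main theorem

Rescale the coordinates so that they cover the unit ball $B_1$, and fix $\kappa\in(0,1]$ and $L$ such that
$$|J-J_0|+|g-g_0|\le L|x|^\kappa,\qquad |\Lambda F|\le L,\qquad \int_{B_1}|F|^2\le L .\tag{1.3}$$
Introduce
$$\mathcal L(\rho)=\int_0^\rho\Big(r^{5-2n}\int_{\partial B_r}|\iota_{\partial_r}F|^2\Big)^{1/2}\frac{dr}{r}.\tag{1.4}$$
In a radial gauge, this is the $L^2(\mathbb S)$ length of the path $r\mapsto\delta_r^*A|_{\mathbb S}$.

**Theorem 1.6** *Let $A$ be an instanton obeying (1.3). Then:*

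1. *$\mathcal L(1)$ is bounded by a constant which depends only on $n,k,\kappa$ and $L$.*
2. *$\mathcal L(\rho)=\mathcal O(|\ln\rho|^{-1/(8n-18)})$ as $\rho\to0$.*
3. *Any two tangent cones of $A$ at the origin are gauge equivalent where both are defined.*
4. *With $\mu=|F|^2d\mathrm{vol}_g$, the measures $r^{4-2n}\delta_r^*\mu$ converge as $r\to0$.*

*Assertions 3 and 4 also hold for every Uhlenbeck limit $(A,\mu)$.*

There is a companion result for maps, in which $n=2$ is also allowed.

**Theorem 1.7** *Let $(X,\varpi)$ be a closed symplectic manifold and let $J_X$ be tamed by $\varpi$. Let $u\in W^{1,2}_{loc}(M,X)$ obey $du\circ J=J_X\circ du$ almost everywhere. Suppose that $u$ is locally a strong $W^{1,2}$ limit of smooth maps. Then, at each point, the maps $u\circ\delta_r$ converge in $L^2_{loc}$ as $r\to0$. In particular, the tangent map is unique.*

Here is what was known. For Kähler manifolds, Chen and Sun [CS1], [CS2] proved uniqueness by identifying the cone and its bubbling set in terms of the reflexive sheaf. Their argument rests on local holomorphic sections. For isolated singularities, Yang [Ya] proved uniqueness for Yang–Mills connections with $|F|=\mathcal O(|x|^{-2})$. Jacob, Sá Earp and Walpuski [JSW] obtained the rate $|\ln r|^{-1/2}$ for a class of isolated Kähler singularities. In the non-integrable case, Caniato and Parise [CP] proved uniqueness for tangent cones with an isolated singularity, under further regularity assumptions.

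Caniato and Rivière [CR] proved uniqueness of tangent maps when the target is projective algebraic, following Bellettini's theorem [Be] for integral cycles. The end of their introduction lists as open problems both the case of almost Kähler targets and that of Hermitian Yang–Mills connections in the non-integrable setting.

Assertions 1 and 2 appear to be new in this generality even for Kähler manifolds. On the other hand, Theorem 1.6 gives no algebraic description of the cone, and its exponent is not claimed to be optimal.

The remaining sections are arranged as follows:

Section 2 *Monotonicity and finite length:* Assertions 1 and 2, given a key inequality

Section 3 *Limits:* Assertions 3 and 4

Section 4 *Connections on the 3–sphere:* An estimate for the Chern–Simons invariant

Section 5 *Integers:* Averaging over complex 2–planes

Section 6 *Rational holonomy:* The proof of the key inequality

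Section 7 *Maps:* The proof of Theorem 1.7

Two conventions hold throughout. The letter $\zeta$ denotes a constant, at least 1, which may grow from line to line. The symbol $\|\cdot\|$ denotes an $L^2$ norm, taken over $\mathbb S$ unless another domain is indicated.

### 1.c A comment about the method

The strategy comes from Taubes' study [Ta] of pseudo-holomorphic subvarieties near the zero circle of a self-dual 2–form. In Sections 2–4 of that paper, Stokes' theorem gives a monotone quantity, and two discrete constraints then pin down the dilation limits. First, the multiplicities in a limit are intersection numbers with explicit holomorphic test surfaces. Second, the parameter in the family of model cones cannot drift, because a cone closes up only when a certain period is rational.

The test surfaces used here are the complex 2–planes through the origin, and Chern numbers replace the intersection numbers. The rational periods are the holonomy angles of Example 1.3.

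These invariants do not distinguish the members of a continuous family of cones, so a further step is needed. The step is to prove both constraints, with errors, for connections that are only close to being cones. The error in the monotone quantity turns out to be *superlinear* in the radial curvature. This is an inequality of Łojasiewicz type, and it gives finite length by the argument familiar from Simon [Si]. A finite dimensional relative is Neeman's inequality [Ne] for moment maps. The proof below never linearizes at a cone, which is why singularities and bubbles do no harm.

## 2 Monotonicity and finite length

Given a connection $A$ on the sphere $\mathbb S$, define a number $\Theta(A)$ and a Hermitian endomorphism $K$ by
$$\Theta(A)=\int_{\mathbb S}q(F)\wedge\vartheta\wedge d\vartheta^{n-3},\qquad \frac{iF}{2\pi}\wedge\vartheta\wedge d\vartheta^{n-2}=K\,\mathrm{vol}.\tag{2.1}$$
The key inequality follows. Note that it assumes no equation for $A$.

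**Proposition 2.1** *Set $N=8n-16$. Given $R$, there is a constant $\zeta=\zeta(n,k,R)$ with the following property. Let $\Sigma\subset\mathbb S$ be closed with $\mathcal H^{2n-5}(\Sigma)<\infty$. Let $A$ be a smooth unitary connection of rank $k$ over $\mathbb S-\Sigma$ such that $\|F\|\le R$ and $q(F)$ is closed on $\mathbb S$. If $\varepsilon>0$ and $\|\iota_\xi F\|+\|K\|\le\varepsilon$, then*
$$\operatorname{dist}\big(\Theta(A),\,(2\cdot k!)^{-2}\,\mathbb Z\big)\le\zeta\,\varepsilon^{N/(N-1)} .\tag{2.2}$$

This proposition is proved in Sections 4–6. It is assumed until then.

**Proof of Assertions 1 and 2 of Theorem 1.6** There are three steps.

**Step 1** Write $r=e^{-t}$, and use the product metric on the cylinder $[0,\infty)\times\mathbb S$. Set
$$E(t)=\int_{\{t\}\times\mathbb S}|F|^2,\qquad b(t)^2=\int_{\{t\}\times\mathbb S}|\iota_{\partial_t}F|^2,\qquad \eta(t)=e^{-\kappa t}.$$
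Up to a normalizing constant, $\mathcal L(e^{-t})=\int_t^\infty b$. The energy bound controls $\int_0^{t_0}b$ for any fixed $t_0$. It is therefore enough to consider $t\ge t_0$, with $t_0$ large in terms of $n,k,\kappa$ and $L$.

Write $F=F^\circ+F'$, where $F^\circ$ is the primitive $(1,1)$ part for the flat structure. By (1.3),
$$|F'|\le\zeta\eta\,(|F|+1).\tag{2.3}$$

Two facts from linear algebra are needed. First, on $\mathbb C^m$ with $m\geq 2$ and standard form $\omega$, a primitive $(1,1)$ form $G$ with values in $\mathfrak u(k)$ has $q(G)\wedge\omega^{m-2}=c_m|G|^2\omega^m$ with $c_m>0$.

Second, write $F^\circ=\sum G_{jl}\,dz_j\wedge d\bar z_l$ in a unitary frame whose first vector is radial. Then $G_{jl}^*=G_{lj}$ and $\sum G_{jj}=0$. The density of $q(F^\circ)\wedge d\vartheta^{n-2}$ is a positive multiple of
$$\sum_{j\ge2}\big(|G_{1j}|^2-\operatorname{tr}G_{11}G_{jj}\big)=\sum_{j\ge1}|G_{1j}|^2.\tag{2.4}$$
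The right side is comparable to $|\iota_{\partial_t}F^\circ|^2$, which equals $|\iota_\xi F^\circ|^2$. It also controls the square of the trace of $F^\circ$ on $\ker\vartheta\subset T\mathbb S$, since that trace is $-G_{11}$.

**Step 2** By slicing, the restriction $A_t$ of $A$ to $\{t\}\times\mathbb S$ has the following properties for almost every $t$. Its singular set has finite $\mathcal H^{2n-5}$ measure, its curvature is in $L^2$, and its form $q$ is closed. Since $q(F)$ is closed on the ball, Stokes' theorem gives
$$\Theta(A_t)=(\pi r^2)^{2-n}\int_{B_r}q(F)\wedge\omega^{n-2}$$
for almost every $t$. Use $\Theta(t)$ for the right side, which is locally absolutely continuous. The first fact from Step 1, with $m=n$, and (1.3) give
$$\Theta(t)\ge-\zeta\quad\text{and}\quad\Theta(t_0)\le\zeta .\tag{2.5}$$

Next apply the first fact on $\ker\vartheta$, where $m=n-1$. The components of $F$ other than its primitive $(1,1)$ part on $\ker\vartheta$ are bounded by $\zeta(|\iota_{\partial_t}F|+|F'|)$. So (2.1) gives $E\le\zeta(|\Theta|+b^2+\eta^2(E+1))$. For large $t_0$ this says that
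$$E\le\zeta(|\Theta|+b^2+1).\tag{2.6}$$

Stokes' theorem also identifies $\Theta(t_1)-\Theta(t_2)$ with the integral of $q(F)\wedge d\vartheta^{n-2}$ over the annulus between the two spheres. Then (2.3) and (2.4) give a version of Price's monotonicity formula [Pr]:
$$-\Theta'\ge\zeta^{-1}b^2-\zeta\eta\,(E+1).\tag{2.7}$$

Finally, Step 1 shows that $A_t$ has $\|\iota_\xi F\|+\|K\|\le\zeta(b+\eta(E^{1/2}+1))$. Since $|\Theta|\le\zeta E$, Proposition 2.1 supplies, for each $R$, a finite set $\mathcal F_R$ and a constant $\zeta_R$ such that
$$\operatorname{dist}(\Theta,\mathcal F_R)\le\zeta_R\,(b+\eta)^{N/(N-1)}\quad\text{when }E\le R^2.\tag{2.8}$$

**Step 3** This step uses only (2.5)–(2.8) and the fact that $N>2$. Insert (2.6) into (2.7). For large $t_0$, the result is
$$-\Theta'\ge\zeta^{-1}b^2-\zeta\eta\,(|\Theta|+1).$$
As $\eta$ is integrable, Gronwall's inequality and (2.5) give $|\Theta|\le\zeta$. So, for a suitable constant $\zeta_1$, the functions $W=\Theta+\zeta_1\eta$ and $s=(b^2+\eta)^{1/2}$ obey
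$$-W'\ge\zeta^{-1}s^2.\tag{2.9}$$

Where $s\le1$, the inequality (2.6) bounds $E$ by a fixed $R^2$. Since $\eta\le s^2$, it follows from (2.8) that
$$\operatorname{dist}(W,\mathcal F_R)\le\zeta s^{N/(N-1)}.\tag{2.10}$$
This also holds where $s>1$, because $W$ is bounded. Together, (2.9) and (2.10) give
$$s\le\zeta\,(-W')\operatorname{dist}(W,\mathcal F_R)^{-1+1/N}.\tag{2.11}$$
Now $W$ is bounded and strictly decreasing, and $\operatorname{dist}(\cdot,\mathcal F_R)^{-1+1/N}$ is locally integrable on $\mathbb R$. Thus $\int_{t_0}^\infty s\le\zeta$. This is Assertion 1.

Since $s$ is integrable, (2.10) puts the limit $W_\infty$ in $\mathcal F_R$. For large $t$, the function $V=W-W_\infty$ equals $\operatorname{dist}(W,\mathcal F_R)$, and so $-V'\ge\zeta^{-1}V^{2-2/N}$. Hence $V=\mathcal O(t^{-N/(N-2)})$. By (2.11), $\int_t^\infty s\le\zeta V^{1/N}=\mathcal O(t^{-1/(N-2)})$. This is Assertion 2. ∎

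## 3 Limits

This section deduces the rest of Theorem 1.6. Note first that $\mathcal L(1)$ is finite for an Uhlenbeck limit too, by Assertion 1 and Fatou's lemma.

**Proof of Assertion 3** The radial projection of $S-\{0\}$ to $\mathbb S$ has dimension at most $2n-4$. So almost every real 2–plane $\Pi$ through the origin misses $S-\{0\}$. The average over $\Pi$ of $\int_{\Pi\cap B_1}\big|F|_\Pi\big|$ is at most $\zeta\mathcal L(1)$, so this integral is finite for almost every $\Pi$.

Let $\lambda$ be a closed polygon in $\mathbb C^n-\{0\}$, each of whose edges spans a plane with these two properties. Almost every choice of vertices gives such a polygon. The traces of the holonomies of $A$ around $r_1\lambda$ and $r_2\lambda$ differ by at most $\zeta$ times the integral of the norm of the restricted curvature over the strips swept out by the edges. This integral tends to zero as $r_1,r_2\to0$. So the trace has a limit.

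Now let $A_\infty$ and $A'_\infty$ be tangent cones, defined off $Z$ and $Z'$. Their holonomies have equal traces on almost every polygon in $\mathbb C^n-(Z\cup Z')$. By continuity, the traces agree on every piecewise smooth loop there. Fix a base point. The two holonomies are then unitary representations of the free group on the based loops, and they have the same character. They are therefore unitarily equivalent. As $\mathbb C^n-(Z\cup Z')$ is connected, parallel transport extends this equivalence to a gauge equivalence. ∎

**Proof of Assertion 4** Let $T_t=\delta_{e^{-t}}^*q(F)$, and let $\psi$ be a smooth $(2n-4)$–form with compact support in $\mathbb C^n-\{0\}$. Since $q(F)$ is closed, Cartan's formula gives
$$\Big|\frac{d}{dt}\int T_t\wedge\psi\Big|=\Big|\int\iota_{\partial_t}T_t\wedge d\psi\Big|\le\zeta_\psi\int_{t-\zeta_\psi}^{t+\zeta_\psi}b\,E^{1/2}.$$
By Section 2, $bE^{1/2}\le\zeta(b+b^2)$, and the integral of the latter is at most $\zeta$. So $\int T_t\wedge\psi$ has bounded variation for large $t$, and it converges.

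The rescaled energy measure differs from a fixed multiple of $T_t\wedge\omega^{n-2}$ by a measure of local mass $\mathcal O(\eta)$. By the bound on $\Theta$, its mass in $B_\rho$ is at most $\zeta\rho^{2n-4}$, so nothing concentrates at the origin. This proves the assertion for instantons.

For an Uhlenbeck limit, replace $q(F)$ by a weak limit of the forms $q$ of the approximating sequence. All of the preceding bounds, including that on the variation, are uniform along the sequence. They therefore hold for the limit. ∎

## 4 Connections on the 3–sphere

The proof of Proposition 2.1 starts with the Hopf fibration $S^3\to S^2$. A unitary connection $B$ on $S^3$ has a Chern–Simons invariant $CS(B)\in\mathbb R/\mathbb Z$. This is the integral of $q$ for any extension of $B$ over a compact oriented 4–manifold bounded by $S^3$. Recall that
$$CS(B+c)-CS(B)=\frac1{4\pi^2}\int\operatorname{tr}\big(2c\wedge F_B+c\wedge d_Bc+\tfrac23c\wedge c\wedge c\big).\tag{4.1}$$

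Divide each face of a cube into $m^2$ equal squares, project radially to $S^2$, and apply any rotation. Call the result an *$m$–grid*. Its edges lie on at most $\zeta m$ great circles. Its cells are images of a square of side $1/m$ under maps with uniformly bounded distortion.

**Proposition 4.1** *Let $B$ be a smooth unitary connection of rank $k$ on $S^3$. Suppose that $B$ has trivial holonomy around all Hopf circles over a neighborhood of the edges of an $m$–grid. Then*
$$\operatorname{dist}(CS(B),0)\le\zeta\int_{S^3}\big(|\iota_\xi F_B|^2+m^{-2}|F_B|^2\big),$$
*where $\zeta$ depends only on $k$.*

**Proof of Proposition 4.1** There are three steps.

**Step 1** Suppose that the holonomy is trivial around every Hopf circle. Parallel transport then lifts the circle action to the bundle. Let $\bar B$ be the average of $B$ under this action. It is pulled back from $S^2$. So it extends, with $q=0$, over the associated disk bundle, and $CS(\bar B)=0$.

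The difference $c=B-\bar B$ has $c(\xi)=0$, has average zero under the action, and has Lie derivative $\iota_\xi F_B$. Wirtinger's inequality gives $\|c\|_{S^3}\le\|\iota_\xi F_B\|_{S^3}$. Now use (4.1) at $\bar B$. The 3–forms $c\wedge F_{\bar B}$ and $c\wedge c\wedge c$ vanish, as they are annihilated by $\iota_\xi$. Meanwhile $\iota_\xi(c\wedge d_{\bar B}c)=-c\wedge\iota_\xi F_B$. Thus
$$\operatorname{dist}(CS(B),0)\le\zeta\|\iota_\xi F_B\|_{S^3}^2.\tag{4.2}$$

**Step 2** In general, $B$ will be modified over each cell $Q$ so that Step 1 applies. Identify the tube over $Q$ with $Q\times\mathbb R/2\pi\mathbb Z$, with bounded distortion and with $\xi=\partial_s$. Let $e_Q$ be the integral over this tube of $|\iota_\xi F_B|^2+m^{-2}|F_B|^2$.

Choose the origin of $s$ so that $m^{-2}\int_{Q\times\{0\}}|F_B|^2\le\zeta e_Q$. Frame the bundle over $Q\times\{0\}$ by parallel transport, first along one side of the square and then along the perpendicular segments. The connection form in this frame is an integral of the curvature along those segments. So its squared $L^2$ norm is at most $\zeta e_Q$.

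Extend the frame to $Q\times\mathbb R$ by parallel transport in $s$. The connection becomes a path $B(s)$ of matrix valued 1–forms on $Q$, with
$$\partial_sB=\iota_\xi F_B,\qquad B(s+2\pi)=h^{-1}B(s)h+h^{-1}dh.$$
Here $h:Q\to U(k)$ is the holonomy, which equals 1 near $\partial Q$. It follows that
$$\sup_{|s|\le2\pi}\|B(s)\|_Q^2+\|dh\|_Q^2\le\zeta e_Q.\tag{4.3}$$

Since $\pi_2(U(k))=0$, there is a smooth map $v:Q\times[0,2\pi]\to U(k)$ which equals 1 near $s=0$ and near $\partial Q$, and equals $h^{-1}$ near $s=2\pi$. Changing the frame by $v$ gives a frame on the closed-up tube. In that frame, the connection is $B^v=v^{-1}Bv+v^{-1}dv$.

Fix a function $\chi$ on $[0,2\pi]$ which is 0 near 0 and 1 near $2\pi$. Replace $B^v$ by
$$B'(s)=(1-\chi(s))\,B(s)+\chi(s)\,B(s-2\pi).$$
This form is smooth on the closed-up tube, agrees with $B^v$ near its boundary, and has no $ds$ component. Also, $\int|\partial_sB'|^2\le\zeta e_Q$. Making this replacement over every cell gives a connection $B'$ on $S^3$ with trivial holonomy around all Hopf circles. By (4.2), $\operatorname{dist}(CS(B'),0)\le\zeta\sum_Qe_Q$.

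**Step 3** It remains to compare the two invariants. Set $cs(B)=\operatorname{tr}(B\wedge dB+\frac23B\wedge B\wedge B)$. Then
$$CS(B)-CS(B')=\frac1{4\pi^2}\sum_Q\int_{Q\times[0,2\pi]}\big(cs(B^v)-cs(B')\big).$$
Neither $B(s)$ nor $B'(s)$ has a $ds$ component. So $|cs(B)|\le\zeta|B||\partial_sB|$, and likewise for $B'$. By (4.3), both have integral $\mathcal O(e_Q)$. Next,
$$cs(B^v)-cs(B)=d\operatorname{tr}(B\wedge dv\,v^{-1})-\tfrac13\operatorname{tr}(v^{-1}dv)^3 .$$
The exact term contributes only at $s=2\pi$, where (4.3) bounds it by $\zeta e_Q$.

After division by $4\pi^2$, the last term is the pull-back of a closed 3–form on $U(k)$ with integer periods. The 3–chain defined by $v$ has boundary the 2–cycle $\pm h^{-1}|_Q$, whose area is at most $\zeta e_Q$. When $e_Q$ is small, the isoperimetric inequality in a compact manifold [Fe, 4.4.2] gives an integral 3–current with the same boundary and with mass at most $\zeta e_Q$. So this term contributes an integer plus $\mathcal O(e_Q)$. When $e_Q$ is not small, that conclusion is trivial. Summing over $Q$ completes the proof. ∎

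## 5 Integers

In this section and the next, $A$ is as in Proposition 2.1, and constants depend only on $n,k$ and $R$. One can assume that $\varepsilon$ is small, since (2.2) is otherwise trivial.

Let $\Sigma'$ be the union of the Hopf circles which meet $\Sigma$. It is closed, and $\mathcal H^{2n-4}(\Sigma')<\infty$. At a point of $\mathbb S-\Sigma'$, let $H$ be the holonomy around the Hopf circle through that point. This is a smooth unitary automorphism of the bundle. The formula for the variation of holonomy gives
$$\nabla_\xi H=0,\qquad|\nabla H|\le\zeta a,\tag{5.1}$$
where $a$ is the integral of $|\iota_\xi F|$ over the circle. Note that $\|a\|\le\zeta\varepsilon$.

Write the eigenvalues of $H$ as $e^{2\pi ix}$, and so view the spectrum as a map from $\mathbb P-\pi(\Sigma)$ to the unordered $k$–tuples in $\mathbb R/\mathbb Z$. The distance between two tuples is the largest displacement in an optimal matching. The spectrum of a unitary matrix depends on the matrix in a Lipschitz fashion, so this map has local Lipschitz constant at most $\zeta a$.

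Almost every minimizing geodesic in $\mathbb P$ misses $\pi(\Sigma)$. Integrate along these geodesics, as in the usual proof of the Poincaré inequality. This bounds the mean square distance between the spectra at two points by $\zeta\varepsilon^2$. Hence there is a fixed tuple $\{x_1,\dots,x_k\}$ whose distance $w$ from the spectrum of $H$ obeys
$$\|w\|\le\zeta\varepsilon,\qquad|dw|\le\zeta a.\tag{5.3}$$

Given a smooth $\psi:\mathbb R/\mathbb Z\to\mathbb R$, let $\psi[H]$ be the Hermitian endomorphism which acts as $\psi(x)$ on the $e^{2\pi ix}$ eigenspace of $H$. Let $\mathbb G$ be the Grassmannian of lines in $\mathbb P$, with its invariant probability measure. Its real dimension is $D=4n-8$. Set $p=D/(D-1)$, and note that $p\le4/3$.

**Proposition 5.1** *Fix $\zeta_0$, and let $\varepsilon\le\delta\le1$. Suppose that $|\psi|\le\zeta_0$ and $|\psi'|\le\zeta_0/\delta$. Suppose also that $\psi(x)\equiv x \bmod \mathbb Z$ whenever $x$ is within $\delta$ of some $x_j$. Then $\Psi=\psi[H]$ obeys*
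$$\operatorname{dist}\Big(\Theta(A)+\int_{\mathbb S}\operatorname{tr}(2\Psi K-\Psi^2)\,\mathrm{vol},\ \mathbb Z\Big)\le\zeta(\varepsilon/\delta)^p,\tag{5.4}$$
*where $\zeta$ depends only on $n,k,R$ and $\zeta_0$.*

The next lemma converts information on individual slices into a superlinear estimate for their average.

**Lemma 5.2** *Let $G$ be a compact connected Riemannian manifold of dimension $d\ge2$ and volume 1. If $f\in W^{1,1}(G)$ has mean $\bar f$, then*
$$\operatorname{dist}(\bar f,\mathbb Z)\le4\int_G\operatorname{dist}(f,\mathbb Z)+\zeta\Big(\int_G|df|\Big)^{d/(d-1)}.$$

**Proof of Lemma 5.2** Set $p'=d/(d-1)\le2$ and $U=\operatorname{dist}(f,\mathbb Z)+8|f-\bar f|^{p'}$. After an integer translation and a change of sign, $\bar f\in[0,\frac12]$.

If $\bar f\le\frac14$, then $f\le U$ everywhere. This is clear where $f\le\frac12$. Elsewhere, $f\le2(f-\bar f)$ and $f-\bar f\ge\frac14$.

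If $\bar f>\frac14$, then $U\ge\frac18$ everywhere. The first term of $U$ gives this where $|f-\bar f|\le\frac18$, and the second gives it elsewhere.

In both cases $\bar f\le4\int U$. The Sobolev–Poincaré inequality completes the proof. ∎

**Proof of Proposition 5.1** There are four steps.

**Step 1** Introduce the connection $B=A+2\pi i\Psi\vartheta$ over $\mathbb S-\Sigma'$. By (5.1), $\nabla_\xi\Psi=0$ and $|\nabla\Psi|\le\zeta a/\delta$. The holonomy of $B$ around a Hopf circle is therefore $He^{-2\pi i\Psi}$. This is the identity on the open set where $w<\delta$. The curvature of $B$ is
$$F_B=F+2\pi i\,\nabla\Psi\wedge\vartheta+2\pi i\,\Psi\,d\vartheta .$$

A line $\ell\in\mathbb G$ determines the 3–sphere $Y_\ell=\pi^{-1}(\ell)$. Almost every $Y_\ell$ misses $\Sigma'$, since $\pi(\Sigma)$ has codimension at least three in $\mathbb P$. Using the full pointwise norms from $\mathbb S$, set
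$$\alpha(\ell)^2=\delta^{-2}\int_{Y_\ell}\big(|\iota_\xi F|^2+w^2\big),\qquad\beta(\ell)^2=\int_{Y_\ell}\big(|F|^2+1\big).$$
Then
$$\int_{\mathbb G}\alpha^2\le\zeta(\varepsilon/\delta)^2,\qquad\int_{\mathbb G}\beta^2\le\zeta,\qquad\|\iota_\xi F_B\|_{Y_\ell}\le\zeta\alpha,\qquad\|F_B\|_{Y_\ell}\le\zeta(\alpha+\beta).\tag{5.5}$$

**Step 2** This step constructs a function on $\mathbb G$ whose mean is the number in (5.4).

The form $q(F)$ is closed and integrable, and $H^4(\mathbb S;\mathbb R)=0$. The Green's operator thus gives an integrable 3–form $\gamma_A$, smooth off $\Sigma$, with $d\gamma_A=q(F)$. The integrand in (4.1) for the pair $A,B$ is
$$\tau=\Big(2\operatorname{tr}\big(\Psi\tfrac{iF}{2\pi}\big)-\operatorname{tr}(\Psi^2)\,d\vartheta\Big)\wedge\vartheta .$$
Off $\Sigma'$, one has $d\tau=q(F_B)-q(F)$, and the right side is integrable. This identity holds for currents on all of $\mathbb S$. Indeed, $\tau$ is in $L^2$, and $\Sigma'$, having codimension three, can be cut out by functions whose differentials tend to zero in $L^2$.

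Set $\gamma_B=\gamma_A+\tau$ and $f(\ell)=\int_{Y_\ell}\gamma_B$. By Crofton's formula, the average of the currents $Y_\ell$ is $d\vartheta^{n-2}$. With an integration by parts, this gives
$$\bar f=\int_{\mathbb S}\gamma_B\wedge d\vartheta^{n-2}=\Theta(A)+\int_{\mathbb S}\operatorname{tr}(2\Psi K-\Psi^2)\,\mathrm{vol}.$$

The derivative of $f$ along the vector field generated by $\nu\in\mathfrak u(n)$ is $\int_{Y_\ell}\iota_\nu\, d\gamma_B$. This is Cartan's formula for a smooth 3–form, and it extends to $\gamma_B$ by mollification and Fubini's theorem. Now $d\gamma_B=q(F_B)$, and $\xi$ is tangent to $Y_\ell$. So each term of the integrand has a factor of $\iota_\xi F_B$. By (5.5), $f\in W^{1,1}(\mathbb G)$ and
$$\int_{\mathbb G}|df|\le\zeta\int_{\mathbb G}\alpha(\alpha+\beta)\le\zeta\varepsilon/\delta.\tag{5.6}$$

**Step 3** This step proves that $f(\ell)\equiv CS(B|_{Y_\ell})\bmod\mathbb Z$ when $Y_\ell$ misses $\Sigma'$. By (4.1), it is enough to prove the same statement for $\gamma_A$ and $A$.

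The sphere $Y_\ell$ bounds a 4–dimensional hemisphere in $\mathbb S$. Let $\Delta$ be the image of this hemisphere under an element of $SO(2n)$ near the identity. By slicing and Fubini's theorem, almost every such $\Delta$ has three properties. It meets $\Sigma$ in finitely many points, all interior. The curvature is square integrable on it. Finally, $\int_{\partial\Delta}\gamma_A=\int_\Delta q(F)$.

Around each point of $\Delta\cap\Sigma$, there are 3–spheres in $\Delta$ of radii $\rho_i\to0$ on which $\rho_i\int|F|^2\to0$. Rescale these to unit size. By Uhlenbeck's theorem [Uh], connections on $S^3$ with curvature bounded in $L^2$ have a subsequence that converges weakly in $W^{1,2}$, up to gauge. Here the limit is flat, hence trivial, and so the Chern–Simons invariants tend to zero by (4.1). Therefore $\int_\Delta q(F)\equiv CS(A|_{\partial\Delta})$. Now let the rotation tend to the identity.

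**Step 4** On a great circle in $\ell$, the supremum of $w^2$ is at most $\zeta$ times the integral of $w^2+|dw|^2$. Sum this over the great circles of an $m$–grid, and average over rotations of the grid. By (5.3), some $m$–grid has
$$w^2\le\zeta_2\,m\,\delta^2\alpha^2$$
on all of its edges, with $\zeta_2$ a fixed constant.

If $0<\zeta_2\alpha^2\le\frac12$, take $m$ to be the integer part of $(2\zeta_2\alpha^2)^{-1}$. Then $w<\delta$ near the edges, so Proposition 4.1 applies to $B|_{Y_\ell}$. With Step 3 and (5.5), it gives
$$\operatorname{dist}(f(\ell),\mathbb Z)\le\zeta(\alpha^2+\alpha^4\beta^2).$$
The same bound is trivial for larger $\alpha$, and it follows for $\alpha=0$ by letting $m\to\infty$.

The left side is less than 1, so $\alpha^4\beta^2$ can be replaced by its cube root. Hölder's inequality and (5.5) then give
$$\int_{\mathbb G}\operatorname{dist}(f,\mathbb Z)\le\zeta\int_{\mathbb G}\big(\alpha^2+\alpha^{4/3}\beta^{2/3}\big)\le\zeta(\varepsilon/\delta)^{4/3}.\tag{5.7}$$
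Since $p\le4/3$, Lemma 5.2 with (5.6) and (5.7) proves (5.4). ∎

## 6 Rational holonomy

Proposition 5.1 holds for every choice of the logarithm of $H$. Comparing different choices shows that the holonomy angles are nearly rational, and this leads to (2.2).

**Proof of Proposition 2.1** There are three steps.

**Step 1** Let $\phi$ obey the hypotheses on $\psi$ in Proposition 5.1, and set $\Phi=\phi[H]$. Let $I\subset\{1,\dots,k\}$. Suppose that $\chi:\mathbb R/\mathbb Z\to[0,1]$ is smooth with $|\chi'|\le2/\delta$, equals 1 within $\delta$ of each $x_j$ with $j\in I$, and equals 0 within $\delta$ of the other $x_j$. Set $P=\chi[H]$.

Apply Proposition 5.1 to both $\phi$ and $\phi+\chi$, and subtract. This shows that the integral of $\operatorname{tr}(2PK-2P\Phi-P^2)$ is within $\zeta(\varepsilon/\delta)^p$ of an integer. Where $w<\delta$, the endomorphism $P$ is a projection of rank $|I|$. By (5.3), the remaining set has measure at most $\zeta(\varepsilon/\delta)^2$. Thus
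$$\operatorname{dist}\Big(2\int_{\mathbb S}\operatorname{tr}\big(P(\Phi-K)\big)\,\mathrm{vol},\ \mathbb Z\Big)\le\zeta(\varepsilon/\delta)^p.\tag{6.1}$$

**Step 2** Set $\Gamma=(2\cdot k!)^{-1}\mathbb Z$ and $\delta_1=\varepsilon^{p/(1+p)}$, so that $(\varepsilon/\delta_1)^p=\delta_1$. This step proves that
$$\operatorname{dist}(x_j,\Gamma/\mathbb Z)\le\zeta\delta_1\quad\text{for each }j.\tag{6.2}$$

Some point of the circle has distance at least $1/2k$ from every $x_j$. So there is a smooth $\phi$ with $|\phi|+|\phi'|\le\zeta$ which obeys $\phi(x)\equiv x$ within $1/4k$ of each $x_j$.

Given $j$, let $I$ index the points that can be reached from $x_j$ by steps of length at most $4\delta_1$ within the tuple. These points lie within $4k\delta_1$ of $x_j$, and they are more than $4\delta_1$ from the others. So a function $\chi$ as in Step 1 exists for $\delta=\delta_1$.

Where $w<\delta_1$, one has $\operatorname{tr}(P\Phi)=|I|\phi(x_j)+\mathcal O(\delta_1)$. The integral of $\operatorname{tr}(PK)$ is $\mathcal O(\varepsilon)$. Thus (6.1) puts $2|I|\phi(x_j)$ within $\zeta\delta_1$ of an integer. This gives (6.2).

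**Step 3** Because of (6.2), Step 1 can now be repeated with a separation that does not depend on $\varepsilon$. Let $8\delta_0$ be the spacing of $\Gamma$, and assume $\varepsilon$ is so small that the distances in (6.2) are less than $\delta_0$.

Take a new, fixed $\phi$ with $\phi(x)=x$ on $[-3\delta_0,1-5\delta_0]$. For each $y\in\Gamma\cap[0,1)$, take $\chi_y$ equal to 1 within $2\delta_0$ of $y$ and equal to 0 beyond distance $3\delta_0$. Set $P_y=\chi_y[H]$, and let $k_y$ be the number of $x_j$ within $\delta_0$ of $y$. Write
$$\Phi=\Phi_0+\Phi_1,\qquad\Phi_0=\sum_y y\,P_y.$$
Then $|\Phi_1|\le\zeta(\delta_1+w)$, and so $\|\Phi_1\|\le\zeta\delta_1$. Now integrate the identity
$$\operatorname{tr}(2\Phi K-\Phi^2)=-2\operatorname{tr}\big(\Phi_0(\Phi-K)\big)+\operatorname{tr}(\Phi_0^2)+\operatorname{tr}(2\Phi_1K-\Phi_1^2).$$
The three terms on the right contribute as follows:

- The first is within $\zeta\varepsilon^p$ of $\Gamma$, by (6.1) with $\delta=\delta_0$.
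- The second is within $\zeta\varepsilon^2$ of $\sum_yk_yy^2$, which lies in $(2\cdot k!)^{-2}\mathbb Z$.
- The third has absolute value at most $\zeta\delta_1^2$.

By Proposition 5.1 with $\delta=\delta_0$, the sum of $\Theta(A)$ and these three contributions is within $\zeta\varepsilon^p$ of an integer. Since $\varepsilon^p\le\delta_1^2$, it follows that $\Theta(A)$ is within $\zeta\delta_1^2$ of $(2\cdot k!)^{-2}\mathbb Z$. Finally,
$$\frac{2p}{1+p}=\frac{2D}{2D-1}=\frac N{N-1},$$
so $\delta_1^2=\varepsilon^{N/(N-1)}$. This proves Proposition 2.1, and with it Theorem 1.6. ∎

## 7 Maps

For maps, the test surfaces are the complex lines through the origin, and there is no holonomy to consider. Let $n\ge2$. Given $u:\mathbb S\to X$ and a closed 2–form $\sigma$ on $X$, set
$$\Theta_\sigma(u)=\int_{\mathbb S}u^*\sigma\wedge\vartheta\wedge d\vartheta^{n-2}.$$

**Proposition 7.1** *Given $R$, there are a finite set $\mathcal F_R$ and a constant $\zeta$ such that every smooth $u:\mathbb S\to X$ with $\|du\|\le R$ obeys*
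$$\operatorname{dist}(\Theta_\varpi(u),\mathcal F_R)\le\zeta\,\|du(\xi)\|^{2n/(2n-1)}.$$

**Proof of Proposition 7.1** Set $\varepsilon=\|du(\xi)\|$. Suppose first that $\sigma$ has integer periods. Write $u^*\sigma=d\gamma$, and let $f$ be the function on $\mathbb P$ obtained by integrating $\gamma$ around the Hopf circles. Its mean is $\Theta_\sigma(u)$. Cartan's formula gives $\int|df|\le\zeta\int|du(\xi)||du|\le\zeta\varepsilon$.

Each value of $f$ is the integral of $u^*\sigma$ over a disk in $\mathbb S$ bounded by the corresponding circle. A short loop in $X$ bounds a disk whose area is at most $\zeta$ times its squared length. Joining the two disks shows that $\operatorname{dist}(f,\mathbb Z)\le\zeta\oint|du(\xi)|^2$. For a loop that is not short, this bound is trivial.

Lemma 5.2, with $d=2n-2$, and the bound $\varepsilon\le R$ now give $\operatorname{dist}(\Theta_\sigma(u),\mathbb Z)\le\zeta\varepsilon^{2n/(2n-1)}$.

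To finish, write $\varpi=\sum c_j\sigma_j$, a finite real combination of closed forms with integer periods. Each $|\Theta_{\sigma_j}(u)|$ is at most $\zeta R^2$. So one can take $\mathcal F_R$ to consist of the sums $\sum c_jm_j$ with integers $|m_j|\le\zeta R^2+1$. ∎

**Proof of Theorem 1.7** Use the cylinder from Section 2, and let $u_t$ be the restriction of $u$ to $\{t\}\times\mathbb S$. Set $E(t)=\|du\|^2$ and $b(t)=\|\partial_tu\|$, with the norms taken on that sphere. Strong approximation shows that $u^*\varpi$ is closed. So, for almost every $t$,
$$\Theta(t):=(\pi r^2)^{1-n}\int_{B_r}u^*\varpi\wedge\omega^{n-1}=\Theta_\varpi(u_t),$$
and $\Theta(t_1)-\Theta(t_2)$ is the integral of $u^*\varpi\wedge d\vartheta^{n-1}$ over the annulus between the two spheres.

The equation for $u$ gives $|du\circ J_0-J_X\circ du|\le\zeta\eta|du|$. Since $\varpi$ tames $J_X$, every unit vector $\nu$ obeys
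$$u^*\varpi(\nu,J_0\nu)\ge\zeta^{-1}|du(\nu)|^2-\zeta\eta|du|^2.$$
Summing this over all directions gives (2.5). Summing over the directions in $\ker\vartheta\subset T\mathbb S$, and using $\|du(\xi)\|\le\zeta(b+\eta E^{1/2})$, gives (2.6). Taking $\nu$ radial gives (2.7).

For almost every $t$, the map $u_t$ is a strong $W^{1,2}(\mathbb S)$ limit of smooth maps. Proposition 7.1 passes to such limits, and it gives (2.8) with $N=2n$.

Step 3 of Section 2 now shows that $\int_{t_0}^\infty\|\partial_tu\|\,dt$ is finite. So $u_t$ converges in $L^2(\mathbb S)$ as $t\to\infty$. As $X$ is compact, $u\circ\delta_r$ converges in $L^2_{loc}(\mathbb C^n)$. ∎
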